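# Expanders contain all bounded-degree spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $(n,d,\lambda)$-graph with $d/\lambda\ge K\Delta^{14}$ contains every $n$-vertex tree of maximum degree at most $\Delta$, where $K$ is an absolute constant. This answers a 2007 question of Alon, Krivelevich and Sudakov. The proof uses only vertex expansion, so it also shows that $\ln n/n$ is the sharp threshold for $G(n,p)$ to contain all bounded-degree spanning trees. The main new ingredient is an absorber of linear size, found by counting the vertex sets of partial embeddings.

## 1. Introduction

Call an $n$-vertex graph **$\Delta$-universal** if it contains every $n$-vertex tree of maximum degree at most $\Delta$. An $(n,d,\lambda)$-graph is a $d$-regular $n$-vertex graph whose nontrivial eigenvalues have absolute value at most $\lambda$. An $n$-vertex graph is a **$C$-expander** if every set $X$ with $|X|<n/2C$ has at least $C|X|$ neighbours outside $X$, and there is an edge between any two disjoint sets of size at least $n/2C$.

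Alon, Krivelevich and Sudakov [1] asked whether $d/\lambda\ge C(\Delta)$ forces $\Delta$-universality. See [15] for a recent statement of this problem. The previous results are as follows.

- Johannsen, Krivelevich and Samotij [12] proved universality for expanders with expansion polynomial in $n$. Han and Yang [8] showed that $d/\lambda\ge 2\Delta^{5\sqrt{\log n}}$ suffices.
- The best general bound was $d/\lambda\ge C(\Delta)\log^3n$, due to Hyde, Morrison, Müyesser and Pavez-Signé [11].
- For constant $d/\lambda$, Pavez-Signé [14] embedded bounded-degree spanning trees with linearly many leaves, and deduced that the square of the graph is $\Delta$-universal.
- Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [5] proved that $C$-expanders are Hamiltonian for large constant $C$. This settles the case $\Delta=2$.
- Montgomery [13] proved that $G(n,C(\Delta)\ln n/n)$ is $\Delta$-universal with high probability. Cohen Antonir, Lichev and Zhukovskii [3] replaced $C(\Delta)$ by a large absolute constant. The sharp constant $1$ was known for special classes of trees; see, for example, [10].

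We answer the question in full. For a vertex set $X$, let $\Gamma(X)$ be the set of all vertices with a neighbour in $X$; it may meet $X$. Call a graph **$m$-joined** if, whenever $|X|\ge m$, fewer than $m$ vertices lie outside $\Gamma(X)$. This property passes to induced subgraphs.

**Theorem 1.** *There is an absolute constant $K_0$ such that the following holds for all integers $\Delta\ge2$ and $m\ge1$. Let $G$ be an $m$-joined graph on $n\ge K_0\Delta^{14}m$ vertices, with $|\Gamma(X)|\ge10\Delta^6|X|$ whenever $|X|\le m$. Then $G$ is $\Delta$-universal.*

**Corollary 2.** *There is an absolute constant $K$ such that the following hold for all $\Delta\ge2$.*

*(a) Every $(n,d,\lambda)$-graph with $d/\lambda\ge K\Delta^{14}$ is $\Delta$-universal.*

*(b) Every $C$-expander with $C\ge K\Delta^{14}$ is $\Delta$-universal.*

*(c) For fixed $d\ge K\Delta^{28}$, the random $d$-regular graph is $\Delta$-universal with high probability.*

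*(d) If $\Delta\le(\ln n)^{1/15}$ and $np\ge\ln n+20\Delta^6\ln\ln n$, then $G(n,p)$ is $\Delta$-universal with high probability.*

The bound in (d) is $(1+o(1))\ln n$, which matches the connectivity threshold. We have not optimised the exponent $14$. A construction in [12] shows that in (b) it cannot be replaced by any number below $2$.

**The idea.** Consider paths that start at a fixed vertex. Record only the vertex set $U$ and the last vertex $x$, and count the pairs $(U,x)$ as the paths grow. If a typical $U$ has few possible last vertices, expansion multiplies the count by a large constant in the next step. Otherwise the count drops by at most a constant factor. There are at most $n2^n$ pairs, so at almost every step a typical $U$ has many possible last vertices.

When this happens at two consecutive steps, there are several vertices $y$ and a single vertex $z$ such that each set $U\cup\{y,z\}$ is spanned by a path ending at $z$. These vertices $y$ are interchangeable. We record this fact, at the cost of a constant factor in the count, and continue. The result is a linear number of vertices that can be exchanged independently. For a general tree we also record the isomorphism types of the parts still to be embedded.

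Section 3 uses this idea to build an absorber. Section 4 embeds the rest of the tree so that the unused vertices can be absorbed.

The supporting tools adapt known ideas. Lemma 3 is a form of the extendability method of Friedman–Pippenger [7], Haxell [9] and Glebov–Johannsen–Krivelevich; see [4, 13]. Robustly matchable bipartite graphs, and covering a set in rounds, come from Montgomery [13]. The depth-first search in Section 4 is in the style of [2]. We prove everything needed for Theorem 1 apart from Hall's theorem.

## 2. Tools

Throughout Sections 2–4, $G$ is an $m$-joined graph with vertex set $V$. We write $U+y$ and $U-y$ for adding and removing an element.

For $F\subseteq V$ and $b:V\to\mathbb Z_{\ge0}$, call the pair $(F,b)$ **good** if
$$|\Gamma(X)\cap F|\ge b(X):=\sum_{x\in X}b(x)\qquad\text{whenever }|X|\le m.$$
Enlarging $F$ or decreasing $b$ preserves goodness. A vertex $y\in F$ is **safe** if $(F-y,b)$ is good.

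If $(F,D)$ is good for a constant $D$, and $|B|\le m$, then Hall's theorem gives pairwise disjoint sets of $D$ neighbours in $F$, one for each vertex of $B$. We call these **private neighbours**.

**Lemma 3.** *Let $(F,b)$ be good, with $b\le D$ and $|F|\ge(2D+1)m$.*

*(a) At most $Dm$ vertices of $F$ are not safe.*

*(b) If $|E|\le m$ and $(F,b+1_x)$ is good for every $x\in E$, then $\Gamma(E)$ contains at least $b(E)$ safe vertices.*

*(c) If $b(x)\ge2$, then $x$ has a neighbour $y\in F$ such that $(F-y,b-1_x)$ is good.*

*(d) If $y\notin F$ is a neighbour of $x$, then $(F+y,b+1_x)$ is good.*

*Proof.* The function $s(X)=|\Gamma(X)\cap F|-b(X)$ is submodular. It is nonnegative for $|X|\le m$. It is positive for $m\le|X|\le2m$, since then $|\Gamma(X)\cap F|>|F|-m\ge2Dm$.

Call $X$ tight if $|X|\le2m$ and $s(X)=0$. Tight sets have fewer than $m$ elements, so by submodularity the union of two tight sets is tight. Let $Z$ be the union of all tight sets. Every vertex of $F\setminus\Gamma(Z)$ is safe, and $|\Gamma(Z)\cap F|=b(Z)\le Dm$. This proves (a).

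In (b), the hypothesis implies $E\cap Z=\emptyset$. Hence $|\Gamma(E\cup Z)\cap F|\ge b(E)+b(Z)$, so $\Gamma(E)$ contains at least $b(E)$ vertices of $F\setminus\Gamma(Z)$. For (c), apply (b) to $(F,b-1_x)$ and $E=\{x\}$. Part (d) follows from the definition. ∎

**Lemma 4.** *If $R\subseteq V$ and $|R|\ge(2D+3)m$, then there is $B\subseteq V$ with $|B|<m$ such that $(R\setminus B,\,D1_{V\setminus B})$ is good.*

*Proof.* Take $B$ maximal subject to $|B|<m$ and $|\Gamma(B)\cap(R\setminus B)|\le D|B|$. Suppose that $X\subseteq V\setminus B$, with $|X|\le m$, has fewer than $D|X|$ neighbours in $R\setminus B$. Then $B'=B\cup X$ satisfies the second condition, so $m\le|B'|<2m$. But joinedness gives
$$|\Gamma(B')\cap(R\setminus B')|>|R|-3m\ge2Dm,$$
a contradiction. ∎

In a rooted tree, a **leaf** is a vertex without children. A **branch** at $u$ consists of an edge from $u$ to a child, together with everything below that child. We write $|S|$ and $e(S)$ for the numbers of vertices and edges of $S$.

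**Lemma 5.** *Let $s$ be a positive integer. A rooted tree with at least $s$ edges has a vertex $u$ and a union $S$ of branches at $u$ with $s\le e(S)<2s$.*

*Proof.* Take a deepest vertex $u$ with at least $s$ proper descendants. Each branch at $u$ has at most $s$ edges. Add branches until there are at least $s$ edges. ∎

**Lemma 6.** *Consider a bipartite graph with sides $P,Z$, where $|P|\ge6\mu$ and $|Z|\ge7\mu$. Suppose there is an edge between any $\mu$ vertices of $P$ and any $\mu$ vertices of $Z$. Then there are $P'\subseteq P$ and disjoint $Z_0,R\subseteq Z$, with $|R|=2\mu$, such that $P'$ has a perfect matching to $Z_0\cup R'$ for every $\mu$-element set $R'\subseteq R$.*

*Proof.* Fix $P_1\subseteq P$ and $Z_1\subseteq Z$ of size $4\mu$. Choose a maximal pair $B_P\subseteq P$, $B_Z\subseteq Z$, both of size less than $\mu$, such that
$$|\Gamma(B_P)\cap(Z_1\setminus B_Z)|\le|B_P|,\qquad|\Gamma(B_Z)\cap(P_1\setminus B_P)|\le|B_Z|.$$
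Every $X\subseteq P\setminus B_P$ with $|X|\le\mu$ has at least $|X|$ neighbours in $Z_1\setminus B_Z$. Otherwise, adding $X$ to $B_P$ preserves both inequalities, so $\mu\le|B_P\cup X|<2\mu$. But a set of this size has more than $2\mu$ neighbours in $Z_1\setminus B_Z$. The symmetric statement holds for subsets of $Z\setminus B_Z$.

Choose $P'$ of size $5\mu$ with $P_1\setminus B_P\subseteq P'\subseteq P\setminus B_P$. Choose $Z_0$ of size $4\mu$ with $Z_1\setminus B_Z\subseteq Z_0\subseteq Z\setminus B_Z$. Choose $R\subseteq Z\setminus(B_Z\cup Z_0)$ of size $2\mu$.

Suppose $X\subseteq P'$ violates Hall's condition into $Z_0\cup R'$. Then $|X|>\mu$, so $X'=(Z_0\cup R')\setminus\Gamma(X)$ has size less than $\mu$. Its neighbours in $P'$ lie in $P'\setminus X$, which is smaller than $X'$. This contradicts the symmetric statement. ∎

## 3. An absorber of linear size

**Proposition 7.** *There is an absolute constant $K_1$ such that the following holds. Let $G$ be $m$-joined with $N\ge K_1\Delta m$ vertices, and put $\mu=\lfloor N/2400\rfloor$. Let $S$ be a rooted tree of maximum degree at most $\Delta$, with $N/25\le|S|\le N/10$.*

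*Then there are disjoint $A,R\subseteq V$ and a vertex $v\in A$, with $|R|=2\mu$, such that for every $\mu$-element set $R'\subseteq R$, some embedding of $S$ has image $A\cup R'$ and maps the root to $v$.*

The proof occupies this section.

### 3.1 Reduction to exchangeable vertices

Set
$$r=10^8,\qquad\Lambda=e^{1000}\Delta,\qquad L=\lceil(4r+4)\Lambda\rceil,\qquad D=L+\Delta.$$
Since $D=O(\Delta)$, we may choose $K_1$ so that
$$r(D+2)m\le N/4.\tag{1}$$
In particular, $\mu\ge N/2500\ge\Delta m$.

Lemma 4 gives $V_0\subseteq V$, with $|V_0|>N-m$, such that $(V_0,D1_{V_0})$ is good. Fix a safe vertex $v\in V_0$. All embeddings in this section map the root to $v$. For $U\subseteq V_0$ write $F_U=V_0\setminus U$. If $|U|\le|S|$, then $|F_U|\ge3N/4$, so the size hypothesis of Lemma 3 will always hold.

Suppose we are given $Q\subseteq U-v$ and a set $H(w)\subseteq V$ for each $w\in Q$. A **variant** of $(U,Q)$ is a set
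$$(U\setminus Q')\cup f(Q'),$$
where $Q'\subseteq Q$ and $f:Q'\to F_U$ is an injection with $f(w)\in H(w)$ for all $w\in Q'$. In particular, $U$ is a variant. It suffices to find $H,U,Q$ such that:

(i) $|Q|\ge N/400$;

(ii) for any $\mu$-element sets $X\subseteq Q$ and $X'\subseteq F_U$, some $w\in X$ has $H(w)\cap X'\neq\emptyset$;

(iii) every variant of $(U,Q)$ is the image of an embedding of $S$.

Indeed, apply Lemma 6 with sides $Q$ and $F_U$, joining $w$ to $H(w)\cap F_U$, and put $A=(U\setminus P')\cup Z_0$. Each set $A\cup R'$ is then a variant.

Let $\ell$ be the number of leaves of $S$. If $\ell\ge N/400$, embed $S$ in $V_0$ one vertex at a time by Lemma 3(c). Let $U$ be the image and $Q$ the image of the leaves. For $w\in Q$, let $H(w)$ be the neighbourhood in $G$ of its parent. Then (i) and (iii) hold. Any $\mu$ leaves have at least $\mu/\Delta\ge m$ parents, so (ii) holds too.

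From now on, assume $\ell<N/400$.

### 3.2 States

**The sets $H(w)$.** Let $\pi_1$ be the identity on $V$, and let $\pi_2,\dots,\pi_r$ be independent uniformly random permutations of $V$. Put $H(w)=\{\pi_1(w),\dots,\pi_r(w)\}$. For fixed $\mu$-element sets $X,X'$, the probability that every $\pi_i(X)$ misses $X'$ is at most $\exp(-(r-1)\mu^2/N)<4^{-N}$. We can therefore fix $H$ so that (ii) holds for all choices of $U$ and $Q$. Moreover, $w\in H(w)$, $|H(w)|\le r$, and each vertex belongs to $H(w)$ for at most $r$ vertices $w$.

**Special edges.** At least $|S|-2\ell\ge7N/200$ non-root vertices of $S$ have exactly one child. Choose $q\ge7N/400$ of them whose depths have the same parity. Call the edges from these vertices to their parents **special**, and all other edges **ordinary**. Directly below a special edge there is exactly one edge, and it is ordinary.

**Patterns.** Order the children of each vertex of $S$ by nonincreasing subtree size. A **pattern** is an isomorphism class of ordered rooted trees whose edges are marked special or ordinary. The one-vertex pattern is **trivial**. The **degree** of a pattern is the number of branches at its root.

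A **stage** is a subtree of $S$ that contains the root and, with each vertex, all its earlier siblings. The **remainder** at a vertex $u$ of a stage is the pattern formed by $u$ and those branches at $u$ whose top edges are not in the stage.

A **state** is a tuple $(U,Q,\tau,x)$. Here $v\in U\subseteq V_0$ and $Q\subseteq U-v$, the function $\tau$ labels each vertex of $V_0$ with a pattern, and $x\in U$ is called the **head**. We require two properties.

**(S1)** Every variant $Y$ of $(U,Q)$ is the image of an embedding $\varphi$ of some stage, such that $\tau(\varphi(u))$ is the remainder at $u$ for every vertex $u$ of that stage, and $\tau$ is trivial outside $Y$.

**(S2)** The pair $(F_U,b_{U,\tau})$ is good, where
$$b_{U,\tau}(y)=\begin{cases}L+\deg\tau(y)&y\in U,\\ D&y\in F_U,\\0&y\notin V_0.\end{cases}$$

Note that $b_{U,\tau}\le D$. A state records neither the stage nor the embedding.

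The **initial state** has $U=\{v\}$, $Q=\emptyset$, head $v$, $\tau(v)=S$, and all other labels trivial. It satisfies (S2) because $v$ is safe.

A state is **idle** if the label of its head is trivial. Otherwise it is **ordinary** or **special**, according to the top edge of the first branch of that label.

### 3.3 Embedding one more vertex

Let $\mathcal A$ be a family of states that are either all ordinary or all special. For $(U,Q,\tau,x)\in\mathcal A$, let $\beta$ be the first branch of $\tau(x)$, and obtain $\tau^-$ from $\tau$ by deleting that branch. The **core** of the state is
$$\kappa=(U,Q,\tau^-,\beta).$$
A state is determined by its core and its head. Let $E(\kappa)$ be the set of heads of states in $\mathcal A$ with core $\kappa$. Call $\kappa$, and these states, **rich** in $\mathcal A$ if $|E(\kappa)|\ge m$, and **poor** otherwise.

For each $x\in E(\kappa)$, the pair $(F_U,b_{U,\tau^-}+1_x)$ is good by (S2). An **exit** of $\kappa$ is a vertex of $\Gamma(E(\kappa))\cap F_U$ that is safe for $(F_U,b_{U,\tau^-})$. Lemma 3 and joinedness give the following bounds.

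**(E1)** A poor core has at least $L|E(\kappa)|$ exits.

**(E2)** For a rich core, all but at most $(D+1)m$ vertices of $F_U$ are exits. In particular, it has at least $N/2\ge|E(\kappa)|/2$ exits.

Let $\beta^\downarrow$ be the pattern below the top edge of $\beta$. For an exit $y$, define
$$\kappa*y=(U+y,\,Q,\,\tau',\,y),$$
where $\tau'(y)=\beta^\downarrow$ and $\tau'=\tau^-$ elsewhere.

This is a state. Property (S2) holds because $y$ is safe and $b_{U+y,\tau'}\le b_{U,\tau^-}$. For (S1), every variant of $(U+y,Q)$ has the form $Y+y$, where $Y$ is a variant of $(U,Q)$ avoiding $y$. Choose $x\in E(\kappa)$ adjacent to $y$. The state with core $\kappa$ and head $x$ provides an embedding $\varphi$ with image $Y$. Extend it by mapping the first missing child of $\varphi^{-1}(x)$ to $y$.

Let $\mathcal A^+$ be the family of all these states $\kappa*y$. The top edge of $\beta$ has the same mark throughout $\mathcal A$, so $\kappa*y$ determines both $y$ and $\kappa$. Writing $p(\mathcal A)$ for the number of poor states in $\mathcal A$, we obtain
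$$|\mathcal A^+|\ge|\mathcal A|/2,\qquad|\mathcal A^+|\ge L\,p(\mathcal A).\tag{2}$$

### 3.4 Gaining an exchangeable vertex

Suppose all states of $\mathcal A$ are special. Then all states of $\mathcal A^+$ are ordinary, so $\mathcal A^{++}$ is defined. Let $\mathcal A^*$ be the family of all states that can be obtained from a member of $\mathcal A^{++}$ by adding one new element to $Q$.

**Lemma 8.** *Either $|\mathcal A^{++}|\ge\Lambda|\mathcal A|$ or $|\mathcal A^*|\ge|\mathcal A|/8$.*

*Proof.* Let $\rho$ be the number of rich cores of $\mathcal A$, so that
$$|\mathcal A|\le p(\mathcal A)+\rho N.\tag{3}$$
Fix a rich core $\kappa=(U,Q,\tau^-,\beta)$. Call $y\in F_U$ **useful** if it is an exit of $\kappa$ and $\kappa*y$ is rich in $\mathcal A^+$. For such $y$, let $\kappa_y$ be the core of $\kappa*y$. Let $p_\kappa$ be the number of exits of $\kappa$ that are not useful. Then $\sum_\kappa p_\kappa\le p(\mathcal A^+)$.

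Choose $w\in F_U$ such that every vertex of $H(w)\cap F_U$ is useful. By (E2) and (1), the number of choices is at least
$$|F_U|-r\big((D+1)m+p_\kappa\big)\ge N/2-rp_\kappa.$$
Next choose $z$ that is an exit of $\kappa_y$, with respect to $\mathcal A^+$, for every $y\in H(w)\cap F_U$. Again by (E2) and (1), the number of choices is at least
$$|F_U|-r\big((D+1)m+1\big)\ge N/2.$$
The pattern $\beta^\downarrow$ has exactly one branch, so $y$ has trivial label in $\kappa_y*z$. Therefore
$$\kappa_y*z=(U+y+z,\,Q,\,\tau_z,\,z),$$
where **the labelling $\tau_z$ does not depend on $y$**. We claim that
$$(U+w+z,\,Q+w,\,\tau_z,\,z)\tag{4}$$
is a state. It inherits (S2) from $\kappa_w*z$. For (S1), take a variant of $(U+w+z,Q+w)$. Let $y$ be the vertex replacing $w$, or let $y=w$ if $w$ is not replaced. Then $y\in H(w)\cap F_U$, and the same set is a variant of $(U+y+z,Q)$. The state $\kappa_y*z$ supplies the required embedding.

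Thus (4) belongs to $\mathcal A^*$. Given this state and $w$, we can recover $z$ and $\kappa$, so each state arises at most $N$ times. Consequently
$$|\mathcal A^*|\ge\tfrac12\big(\rho N/2-r\,p(\mathcal A^+)\big).$$
By (2), $p(\mathcal A)\le2|\mathcal A^{++}|/L$ and $p(\mathcal A^+)\le|\mathcal A^{++}|/L$. Substituting into (3) gives
$$|\mathcal A|\le4|\mathcal A^*|+\frac{2r+2}{L}|\mathcal A^{++}|\le4|\mathcal A^*|+\frac{|\mathcal A^{++}|}{2\Lambda}.$$
One of the last two terms is at least $|\mathcal A|/2$. ∎

### 3.5 Running the process

When a state is idle, its head must move. To control the cost, we use the following bookkeeping.

For a pattern $\pi$, define a multiset $J(\pi)$ with one entry for each child $c$ that is not the first child of its parent. The entry is the total number of edges in the branches through $c$ and its later siblings. Every entry is less than $e(\pi)$.

For a state, let $M$ be the multiset consisting of:

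- the entries of $J(\tau(y))$, for all $y\in V_0$;
- the numbers $e(\tau(y))$, for all $y$ other than the head with $\tau(y)$ nontrivial.

Passing from a state with core $\kappa$ and head $x$ to $\kappa*y$ preserves $M$. Indeed, $J(\tau(x))$ consists of $J(\beta^\downarrow)$, $J(\tau^-(x))$ and, if $\tau^-(x)$ is nontrivial, the number $e(\tau^-(x))$.

Start with the family containing only the initial state, for which $M=J(S)$. All states in the current family will have the same $|U|$, $|Q|$ and $M$. While $|U|<|S|$, keep the largest of the three classes of ordinary, special and idle states. Call it $\mathcal A$, and make the corresponding move.

- **Ordinary move.** Replace $\mathcal A$ by $\mathcal A^+$.
- **Special move.** Replace $\mathcal A$ by $\mathcal A^{++}$ if $|\mathcal A^{++}|\ge\Lambda|\mathcal A|$, and by $\mathcal A^*$ otherwise.
- **Idle move.** Some label is nontrivial, so $M\neq\emptyset$. Let $s$ be the largest entry of $M$, and $t$ its multiplicity. Since entries of $J(\pi)$ are less than $e(\pi)$, each state has exactly $t$ vertices $y$ with $e(\tau(y))=s$. Move the head to such a vertex in all possible ways. This gives at least $t|\mathcal A|/N$ states, and removes one copy of $s$ from $M$.

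Each move increases $|U|$ or shrinks $M$, so the process ends. At the end, all labels are trivial and $M$ is empty. There have been at most $|S|$ idle moves and at most $|S|$ other moves. Exactly $q$ moves were special, since each special move removes one special edge from the labels and no other move does. Of these, $q-|Q|$ gained a factor $\Lambda$.

Let $t_s$ be the multiplicity of $s$ in $J(S)$. By (2) and Lemma 8, and allowing a factor $3$ for each choice of class, the final family has size at least
$$72^{-|S|}\,\Lambda^{q-|Q|}\prod_s\frac{t_s!}{N^{t_s}}.\tag{5}$$

We now bound the product. Let $S_c$ be the subtree consisting of $c$ and its descendants. The vertices with $|S_c|\ge2^j$ form a subtree with at most $|S|/2^j$ leaves. An ordered tree has fewer non-first children than leaves. Since children are ordered by size, at most $|S|/2^j$ non-first children $c$ of $S$ have $|S_c|\ge2^j$. Summing over $j\ge0$ gives
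$$\sum_{c\text{ non-first}}\log_2|S_c|\le2|S|.$$
The entry of $J(S)$ belonging to $c$ is at most $\Delta|S_c|$, and there are $\ell-1$ entries. Hence $\prod_s s^{t_s}\le\Delta^\ell4^{|S|}$. Using $t!\ge\xi^te^{-\xi}$ with $\xi=N/s^2$, we get
$$\prod_s\frac{t_s!}{N^{t_s}}\ge\prod_s s^{-2t_s}e^{-N/s^2}\ge\Delta^{-2\ell}\,16^{-|S|}\,e^{-2N}.$$
Since $|S|\le N/10$, the quantity (5) is at least $\Lambda^{q-|Q|}\Delta^{-2\ell}e^{-3N}$.

On the other hand, a final state is determined by $U$, $Q$ and its head. There are therefore at most $N3^N\le e^{2N}$ final states. It follows that
$$\Lambda^{q-|Q|}\le e^{5N}\Delta^{2\ell}\le\Lambda^{N/200}.$$
So $|Q|\ge q-N/200\ge N/400$. Any final state satisfies (i), and it satisfies (iii) by (S1). This proves Proposition 7. ∎

## 4. Covering everything outside a prescribed set

We have no control over the location of the set $R$ in Proposition 7. The next result works for any $R$. From now on, put $a=\Delta^6$.

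**Proposition 9.** *Let $G$ be $m$-joined, and let $\mu\ge15\Delta^{14}m$ be an integer. Let $Y\subseteq V$ and $v\in V\setminus Y$. Let $R,W\subseteq Y$ be disjoint, with $|R|=2\mu$ and $(W,5a)$ good. Let $T$ be a rooted tree of maximum degree at most $\Delta$, with $|Y|-\mu$ edges.*

*Then $T$ has an embedding into $G[Y+v]$ that maps the root to $v$ and covers $Y\setminus R$.*

We first embed most of $T$, leaving a small set $X$ to be covered. We then cover $X$ in rounds, using free vertices of $R$. Vertices that do not expand into $R$ use private neighbours in $X$ instead, so they are covered before those neighbours.

### 4.1 Dividing the tree and embedding most of it

Let $h$ be the least integer with $a^h>2m$, and put $g_k=m\Delta^{14-2k}$. Since $a^h\le2am\le\Delta^7m$, we have
$$g_k\ge\Delta^{h+2k+2}\qquad(0\le k\le h).\tag{6}$$
There will be one **round** for each pair $(i,k)$ with $0\le i\le k\le h$. Order the rounds by decreasing $i$ and, for fixed $i$, by increasing $k$.

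Going through the rounds in reverse order, use Lemma 5 to cut from $T$ a **piece** for round $(i,k)$ with between $3g_k$ and $8g_k$ edges. This is possible because
$$\sum_k8(k+1)g_k\le15\Delta^{14}m\le\mu\le e(T).$$
Let $T_0$ be the remaining tree, which contains the root. Each piece meets the union of $T_0$ and the earlier pieces exactly in its top vertex. The total number $\sigma$ of edges in the pieces satisfies $11am\le\sigma\le\mu$.

Choose $R_1\subseteq R$ of size $\mu+\sigma-11am$. Then $|Y\setminus R_1|=e(T_0)+11am$, and $(Y\setminus R_1,5a)$ is good. Map the root to $v$, and embed the rest of $T_0$ into $Y\setminus R_1$ by Lemma 3(c). The unused set $X\subseteq Y\setminus R_1$ has size $11am\le a^2m$, and $(X,4a)$ is good.

It remains to embed the pieces using $X\cup R_1$, covering all of $X$.

### 4.2 Levels and basic operations

Lemma 4 gives a set $B$, with $|B|<m$, such that $(R_1\setminus B,\,3a1_{V\setminus B})$ is good. Give each $x\in B$ a set $P_0(x)\subseteq X$ of $4a$ private neighbours. Define
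$$X_0=X,\qquad X_1=X\cap B,\qquad X_{i+1}=\{x\in X_i:|P_0(x)\cap X_i|\ge a\}\quad(i\ge1).$$
The private sets are disjoint, so $|X_{i+1}|\le|X_i|/a$ for $i\ge1$. Thus $|X_i|\le ma^{2-i}$ for all $i$, and $X_{h+1}=\emptyset$.

The **level** of $x\in X$ is the largest $i$ with $x\in X_i$. Vertices of $B\setminus X$ have level $h+1$. For $x\in B$, let $P(x)$ consist of the vertices of $P_0(x)$ whose level is lower than that of $x$. Then $|P(x)|\ge3a$.

We maintain a set of **occupied** vertices, initially the image of $T_0$. Let $F$ be the unoccupied part of $R_1\setminus B$. To **grow** from an occupied vertex $x$ is to occupy a new neighbour of $x$, called a **shoot** of $x$. We keep $(F,b)$ good, where $b=0$ on $B$ and
$$b(x)=3a-\#\{\text{current shoots of }x\}\qquad(x\notin B).$$
If $x\notin B$, we choose the shoot in $F$ by Lemma 3(c). If $x\in B$, we choose any unoccupied vertex of $P(x)$. A shoot with no shoots of its own may be **released**, that is, made unoccupied. This preserves goodness by Lemma 3(d). Section 4.4 checks that every growth operation below is possible.

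An embedded vertex is **open** if it has an unembedded child. To **close up**, repeat the following: while an open vertex lies in $B$, embed all its missing children by growing from it. Levels strictly decrease in this process, so it continues for at most $h+1$ generations.

We close up once before the first round. At the start of round $(i,k)$, the occupied vertices will be exactly the image of a subtree of $T$ containing the root, and the following will hold.

**(I1)** The tree $T_0$ and all earlier pieces are embedded. In every other piece, all embedded vertices are within distance $h+1$ of its top.

**(I2)** No open vertex lies in $B$.

**(I3)** All vertices of $X$ of level greater than $i$ are covered. At most $ma^{2-k}$ vertices of level $i$ are uncovered.

These statements hold at the start of the first round $(h,h)$.

### 4.3 One round

Consider round $(i,k)$, and measure depth from the top of its piece.

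**Segments.** For each vertex of the piece at a depth $h+1+j(2k+1)$, with $j\ge0$, choose one downward path of length $2k+1$ in the piece starting there, if one exists. Call these paths **segments**. Two segments meet only when the bottom of one is the top of the other. They therefore form vertex-disjoint downward paths, which we call **chains**.

Fewer than $\Delta^{h+2k+2}$ vertices have depth less than $h+2k+2$. Every other vertex lies below the top of some segment, at distance less than $4k+2$. By (6), the number of segments is at least
$$\frac{3g_k-g_k}{\Delta^{4k+2}}=2ma^{2-k}.\tag{7}$$

**Targets.** Occupy all uncovered vertices of level $i$, and call them **targets**. From each target grow a complete $a$-ary tree of depth $k$, its **funnel**. A funnel has $a^k$ leaves; when $k=0$, its only leaf is the target itself. Initially all targets belong to the **pool**.

**The search.** Process the chains in order of increasing depth of their tops. Stop as soon as the pool has fewer than $m/a^k$ targets.

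To process a chain, first embed its top and any missing ancestors by growing. Let $u_0,u_1,\dots$ be the successive ends of its segments, and start at $u_0$. When the current vertex $u_j$ is not the bottom of the chain, grow from its image a complete $a$-ary tree of depth $k$, called a **probe**. There are two cases.

*Success: a leaf of the probe is adjacent to a leaf of the funnel of a target $x$ in the pool.* This gives a path of length $2k+1$ from the image of $u_j$ to $x$. Embed the next segment along it, and release the rest of the probe. Remove $x$ from the pool and move to $u_{j+1}$.

*Failure: there is no such edge.* Keep the probe occupied until the end of the round, and do one of the following.

- If $j\ge1$ and $u_j$ was embedded by a success, **discard** the target to which it was mapped. Undo the embedding of the segment from $u_{j-1}$ to $u_j$, keeping $u_{j-1}$ embedded. Release the $k$ shoots on that segment that came from its probe, and return to $u_{j-1}$. The discarded target and its funnel stay occupied but are not used again in this round.
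- Otherwise, **skip** the next segment: embed it by growing, and move to $u_{j+1}$.

A skip is never undone. Hence no vertex of $G$ is probed from again in this round after a failure there. In particular, failed probes have pairwise disjoint sets of leaves.

At the moment of any failure, the funnels in the pool have at least $m$ leaves in total. The pool only shrinks, so none of these leaves is adjacent to a leaf of any probe that has failed so far. By joinedness, the failed probes have fewer than $m$ leaves in total. Thus **there are fewer than $m/a^k$ failures**.

There are at most $ma^{2-k}$ successes, so the search ends. Successes and skips together number fewer than $2ma^{2-k}$, so by (7) the search cannot exhaust the chains. It therefore ends with fewer than $m/a^k$ targets in the pool. Every uncovered target is in the pool or was discarded. Hence
$$\text{fewer than }2m/a^k\text{ targets remain uncovered.}\tag{8}$$

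**Finishing the round.** Release all shoots outside the embedding, working from the leaves of the funnels and probes, and make the uncovered targets unoccupied. Embed the rest of the piece by growing, and close up.

Closing up gives (I2). It starts only from vertices $u$ embedded in this round, and the edge above such a vertex lies in the piece just completed. Any later piece that it enters therefore has its top at or below $u$. Since closing up goes at most $h+1$ generations below $u$, (I1) is preserved.

If $k<h$, then (8) gives (I3) for round $(i,k+1)$, since $2m/a^k\le ma^{1-k}$. If $k=h$, then (8) shows that level $i$ is completely covered. For $i\ge1$, the bound on $|X_{i-1}|$ then gives (I3) for round $(i-1,i-1)$.

After the last round $(0,h)$, all of $T$ is embedded and all of $X$ is covered.

### 4.4 All growth operations are possible

A vertex has at most $\Delta$ shoots along embedded edges, at most $a$ in a funnel, and at most $a$ in a current or failed probe. It therefore never needs more than $2a+\Delta\le3a-2$ shoots.

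*Growing from $x\notin B$.* We have $b(x)\ge2$, so only the size of $F$ needs checking. The embedding uses at most $\sigma$ vertices of $R_1$. Funnels use at most $2a^2m$, failed probes at most $2m$, and the current probe at most $2a^h\le4am$. Hence
$$|F|\ge|R_1|-m-\sigma-3a^2m\ge\mu-4a^2m\ge(6a+1)m,$$
and Lemma 3 applies with $D=3a$.

*Growing from $x\in B$.* We claim that no vertex of $P(x)$ has yet been a target. This is clear before the first round. In round $(i,k)$, including its closing up, (I2) shows that $x$ was not embedded at the start of the round. Since $F\cap B=\emptyset$, we have $x\in X$. By (I3), its level is at most $i$. The vertices of $P(x)$ thus have level less than $i$, which proves the claim.

The private sets are disjoint from each other, from $R_1$, and from the image of $T_0$. So the only occupied vertices of $P(x)$ are shoots of $x$. Since $|P(x)|\ge3a$, an unoccupied one exists. This proves Proposition 9. ∎

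## 5. Proofs of the main results

**Proof of Theorem 1.** Take any set $R_0$ of $(20a+3)m$ vertices, and let $B$ be given by Lemma 4 with $D=10a$. By the expansion hypothesis, we can give each vertex of $B$ a set of $10a$ private neighbours. Let $W$ be the union of $R_0$ and these sets. Then $|W|\le31am$, and for $|X|\le m$,
$$|\Gamma(X)\cap W|\ge10a\max\{|X\setminus B|,|X\cap B|\}\ge5a|X|.$$
Thus $(W,5a)$ is good.

Put $N=n-|W|$ and $\mu=\lfloor N/2400\rfloor$. If $K_0$ is large enough, then $N\ge K_1\Delta m$ and $\mu\ge15\Delta^{14}m$.

Let $T$ be an $n$-vertex tree of maximum degree at most $\Delta$. By Lemma 5 with $s=\lceil N/25\rceil$, we can write $T=S\cup T'$, where the trees $S$ and $T'$ share exactly one vertex $u$ and $N/25\le|S|\le N/10$. Root both at $u$.

Apply Proposition 7 to $G-W$ and $S$, obtaining $A$, $R$ and $v$. Put $Y=V(G)\setminus A$. Since $|A|=|S|-\mu$, we have
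$$e(T')=n-|S|=|Y|-\mu.$$
Proposition 9 embeds $T'$ into $G[Y+v]$, with $u$ mapped to $v$, leaving unused exactly a $\mu$-element set $R'\subseteq R$. Proposition 7 provides an embedding of $S$ onto $A\cup R'$, again with $u$ mapped to $v$. Together these embed $T$. ∎

**Proof of Corollary 2.** Take $K$ sufficiently large in terms of $K_0$.

(a) We use the expander mixing lemma: for all vertex sets $X,Y$,
$$\Big|e(X,Y)-\frac dn|X||Y|\Big|\le\lambda\sqrt{|X||Y|},$$
where $e(X,Y)$ counts ordered adjacent pairs. It shows that $G$ is $m$-joined for $m=\lfloor\lambda n/d\rfloor+1$. Any graph with an edge has an eigenvalue at most $-1$, so $\lambda\ge1$ and $m\le2\lambda n/d$.

If $1\le|X|\le m$ and $|\Gamma(X)|=t|X|$, then taking $Y=\Gamma(X)$ gives $d\le2\lambda t+\lambda\sqrt t$. Hence $t\ge d/(3\lambda)$, and Theorem 1 applies.

(b) If $n/2C\le1$, the graph is complete. Otherwise put $m=2\lceil n/2C\rceil\le2n/C$. Any two sets of size $m$ contain disjoint subsets of size $m/2$, so $G$ is $m$-joined. Every set $X$ with $|X|\le m$ has a subset of size at least $|X|/4$ and less than $n/2C$. Hence $|\Gamma(X)|\ge C|X|/4$, and Theorem 1 applies.

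(c) Friedman's theorem [6] states that, for fixed $d\ge3$ and $\varepsilon>0$, the random $d$-regular graph has $\lambda\le2\sqrt{d-1}+\varepsilon$ with high probability. Apply (a), enlarging $K$.

(d) Put $D=10\Delta^6$. By monotonicity, assume $np=\ln n+2D\ln\ln n=(1+o(1))\ln n$. Let $s=\lceil5n\ln\ln n/\ln n\rceil$ and $m=2s$. Then $n\ge K_0\Delta^{14}m$ for large $n$.

The expected number of pairs of disjoint $s$-sets with no edge between them is at most $(en/s)^{2s}e^{-ps^2}=o(1)$. So $G(n,p)$ is $m$-joined with high probability.

For $1\le x\le m$, the probability that some $x$-set has fewer than $Dx$ outside neighbours is at most
$$\binom nx e^{-px(n-(D+1)x)}\sum_{j\le Dx}\frac{(nxp)^j}{j!}\le\left(\frac{e\cdot e^{(D+1)xp}}{x(\ln n)^{D}}\right)^x.$$
Here we bounded the sum by $(enp/D)^{Dx}\le(\ln n)^{Dx}$. If $x\le\sqrt n$, then $(D+1)xp=o(1)$. If $\sqrt n<x\le m$, then $(D+1)xp=o(\ln n)$, so $e^{(D+1)xp}\le x$. The expression in brackets is therefore $O(1/\ln n)$, uniformly in $x$, and the sum of these probabilities is $o(1)$. Theorem 1 applies. ∎
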